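\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Ll}{\mathcal{L}}

\begin{document}

\title{Maximal rank of space curves in all ranges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $d\ge 9$ and $0\le g\le 384^{-1/5}d^{8/5}$ there are smooth connected curves of maximal rank in $\PP^3$ with degree $d$ and genus $g$. Neither the exponent nor the constant can be increased. More generally, we determine all degrees, genera and Hilbert functions of smooth connected space curves of maximal rank.
\end{abstract}

\maketitle

\section{Introduction}

A curve $X\subset\PP^3$ has \emph{maximal rank} if $h^0(\Ii_X(t))\cdot h^1(\Ii_X(t))=0$ for all $t$. This condition is open in the Hilbert scheme. In 1985 Ballico and Ellia conjectured that, for some $K>0$, smooth connected curves of maximal rank exist for every degree $d$ and genus $g\le Kd^{3/2}$. Ballico, Ellia and Fontanari proved the conjecture in \cite{BEF}, with the asymptotic constant $\frac23\,10^{-3/2}\approx 0.021$.

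Set
$$G_A(d,m):=1+(m-1)d-\binom{m+2}{3},\qquad G_A(d):=\max_{m\ge1}G_A(d,m)\sim\tfrac{\sqrt8}{3}\,d^{3/2}.$$
Other known results concern rational, non-special and Brill--Noether curves (\cite{Hi1,BE1,La2}), curves of genus equal or close to $G_A(d,m)$ in the range A (\cite{Fl,BBEM,BE2}), and curves of large genus in the range B (\cite{HH}). Arithmetically Cohen--Macaulay (ACM) curves always have maximal rank, and their Hilbert functions are classified in \cite{GP}.

Our first result is the optimal form of the conjecture.

\begin{theorem}\label{T1}
Set $K:=384^{-1/5}=0.3041\ldots$ For all $d\ge9$ and $0\le g\le Kd^{8/5}$ the Hilbert scheme of $\PP^3$ has a generically smooth component whose general member is a smooth connected curve of maximal rank, of degree $d$ and genus $g$.

Moreover, the least integer $\gamma(d)\ge0$ which is not the genus of a smooth connected curve of degree $d$ and maximal rank satisfies
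$$\gamma(d)=Kd^{8/5}+\tfrac35\,12^{1/5}d^{7/5}+O(d^{6/5}).$$
\end{theorem}

The first statement fails for $(d,g)=(8,8)$, where all smooth curves have type $(3,5)$ on a quadric. In large degree the whole set of genera has a simple description.

\begin{theorem}\label{T2}
Let $d\ge1600$ and $g\ge0$. A smooth connected curve of maximal rank with degree $d$ and genus $g$ exists if and only if either $g\le G_A(d)$ or there is a smooth ACM curve of degree $d$ and genus $g$.
\end{theorem}

The last condition is purely numerical (Section \ref{Schar}). We have not optimized the bound $1600$, but some bound is needed (Remark \ref{R26}).

To treat all degrees we classify Hilbert functions. Throughout, $\binom ab=0$ if $a<b$. Let $X$ be a smooth connected curve of maximal rank and let $s=s(X)$ be the least degree of a surface containing it. Set $p:=h^1(\Ii_X(s-1))$ and $q:=h^0(\Ii_X(s))$. For $i\ge2$ let $b_i$ be the number of entries equal to $s+i$ in the numerical character of a general plane section of $X$. Let $k$ be the last index with $b_k>0$, and set $k:=1$ if there is none. We call $(s,p,q;b_2,\dots,b_k)$ the \emph{type} of $X$, and we set $M:=s-\sum b_i$. By Lemma \ref{Ltype},
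\begin{equation}\label{eqdg}
d=\binom{s+2}2-p-q+\sum_{i=2}^k(i-1)b_i,\qquad g=G_A(d,s)-p+\sum_{i=2}^k\binom i2b_i,
\end{equation}
and for all $n\ge0$
\begin{equation}\label{eqhf}
h^0(\Ii_X(s+n))=\tbinom{n+2}3+(M+1)\tbinom{n+1}2+(p+q)n+q+\sum_{i=2}^kb_i\tbinom{n-i+2}2.
\end{equation}

\begin{theorem}\label{T3}
Fix integers $s,q,k\ge1$ and $p,b_2,\dots,b_k\ge0$, with $b_k>0$ if $k\ge2$. Set $M:=s-\sum b_i$ and define $d,g$ by \eqref{eqdg}. Then $(s,p,q;b_2,\dots,b_k)$ is the type of a smooth connected curve of maximal rank if and only if one of the following holds:
\begin{itemize}
\item[(i)] $k=1$, $d\ge1$ and $g\ge0$;
\item[(ii)] $k\ge2$, the integers $M,b_2,\dots,b_k$ are positive,
\begin{equation}\label{eqc3}
(M+2)p+Mq\le\binom{M+2}3,
\end{equation}
and $(M,p,q)\ne(5,0,7),(7,0,12)$;
\item[(iii)] $(M,p,q)=(0,0,1)$ and the indices $i$ with $b_i>0$ are consecutive.
\end{itemize}
\end{theorem}

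For $g\le G_A(d)$ our curves satisfy $h^1(N_X(-1))=0$, where $N_X$ is the normal bundle, as do those of \cite{BEF}. As recalled there, even $h^1(N_X)=0$ forces $g=O(d^{3/2})$, so this vanishing cannot hold in the whole range of Theorem \ref{T1}.

Let us compare the method with that of \cite{BEF,BE2}. For $g\le G_A(d)$ we also use the Horace method of \cite{Hi1}. However, we attach smooth curves of large genus instead of lines, and we let the number of points of attachment vary. This removes the need for nilpotents. It also controls two consecutive degrees on the same curve, so we never have to compare components of the Hilbert scheme. Between $G_A(d)$ and $Kd^{8/5}$ we show, using sums of four squares, that the genera of ACM curves leave no gap. Theorem \ref{T3} uses rank two reflexive sheaves, in the spirit of \cite{HH}. The existence part of case (ii) rests on a theorem of Hirschowitz \cite{Hi2}, which is used nowhere else.

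The ground field $\KK$ is algebraically closed, of characteristic $0$.

\section{Preliminaries}

\subsection{Numerical characters}\label{Schar}

A \emph{character} of length $s\ge1$ is a sequence of integers $n_0\ge\dots\ge n_{s-1}\ge s$. A finite family of integers is \emph{connected} if its set of values is an interval of $\mathbb Z$. The degree and genus of a character are
\begin{equation}\label{eqchar}
d=\sum_i(n_i-i),\qquad g=1-\frac32d+\frac12\sum_i(n_i^2-i^2).
\end{equation}
For fixed $d$ set
$$U(s):=1+\frac{d^2}{2s}+\frac{d(s-4)}2,\qquad w(s):=\frac{s^3-s}{24},\qquad L(s):=U(s)-w(s).$$
We use the following results of Gruson and Peskine \cite{GP}. Here $X$ is a smooth connected curve of degree $d$ and genus $g$, with general plane section $\Gamma$.
\begin{itemize}
\item[(GP1)] The numerical character $(n_i)$ of $\Gamma$ is connected. Its length $\sigma$ is the least degree of a plane curve containing $\Gamma$, and $h^1(\Ii_\Gamma(t))=\sum_i\max\{n_i-t-1,0\}$ for $t\ge\sigma$. If $X$ is ACM, then $\sigma=s(X)$ and \eqref{eqchar} holds.
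\item[(GP2)] Every connected character comes from a smooth connected ACM curve.
\item[(GP3)] If $s(X)\ge r$ and $d>r(r-1)$, then $g\le U(r)$.
\end{itemize}

For $s$ integers $n_i$ with mean $\bar n$ set
$$v:=\frac12\sum_i(n_i-\bar n)^2=\frac1{2s}\sum_{i<j}(n_i-n_j)^2.$$
For consecutive integers $v=w(s)$. Hence $v\le w(s)$ for a connected family, and $v\ge w(s)$ for distinct integers. A character has $\bar n=d/s+(s-1)/2$, so for a connected character \eqref{eqchar} gives
\begin{equation}\label{eqv}
g=L(s)+v,\qquad 0\le v\le w(s).
\end{equation}
We also have
\begin{equation}\label{eqL}
L(t)-L(t+1)=\frac{d^2}{2t(t+1)}-\frac d2+\frac{t(t+1)}8=\frac{\bigl(d-\binom{t+1}2\bigr)^2}{2t(t+1)}\ge0.
\end{equation}

The next observation is probably well known.

\begin{lemma}\label{Lacm}
Let $X$ be a smooth connected curve of maximal rank, with $g>U(r)$ for some integer $1\le r\le\sqrt d$. Then $X$ is ACM and $s(X)<r$.
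\end{lemma}

\begin{proof}
By (GP3) we have $s:=s(X)<r$, so $d>s^2$. A surface of degree $s$ containing $X$ is integral, and so is its general plane section. By B\'ezout's theorem this section is the only plane curve of degree $\le s$ containing $\Gamma$. Thus for $t\le s$ the map $H^0(\Ii_X(t))\to H^0(\Ii_\Gamma(t))$ is surjective, and $H^1(\Ii_X(t-1))\to H^1(\Ii_X(t))$ is injective. Maximal rank gives $h^1(\Ii_X(t))=0$ for $t\ge s$, hence for all $t$.
\end{proof}

\subsection{Smoothing}

The normal bundle computation below is the one used for hyperplanes in \cite[\S2]{La1}.

\begin{lemma}\label{Lglue}
Let $S$ be a smooth surface of degree $f\in\{1,2\}$ and $\Ll$ an ample line bundle on $S$. Let $C$ be a smooth connected curve transversal to $S$, with $h^1(N_C(-1))=0$. Write $C\cap S=\Gamma\sqcup\Sigma$ with $\Gamma\neq\emptyset$, and assume
$$h^1(S,\Ii_\Gamma\otimes\Ll(-1))=h^0(S,\Ii_\Gamma\otimes\Ll(-3))=0.$$
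Then there is a smooth connected $D\in|\Ll|$ with $D\cap C=\Gamma$. The nodal curve $X:=C\cup D$ satisfies $h^1(N_X(-1))=0$ and is smoothable. There are exact sequences
\begin{equation}\label{eqres}
0\to\Ii_C(t-f)\to\Ii_X(t)\to\Ii_{\Sigma,S}\otimes\Ll^{-1}(t)\to0.
\end{equation}
\end{lemma}

\begin{proof}
Since $h^2(\Ll(-2))=0$, the sheaf $\Ii_\Gamma\otimes\Ll$ is $0$-regular, hence globally generated. Its general section defines a smooth connected curve $D$ which avoids $\Sigma$. At a point of $\Gamma$ take formal coordinates with $S=\{z=0\}$, $C=\{x=y=0\}$ and $D=\{y=z=0\}$. Then $\Ii_X=(y,xz)$. So $X\cap S=D\sqcup\Sigma$ as schemes, and \eqref{eqres} is the residual sequence of $S$.

The line bundle $N_{D/S}=\Ll|_D$ is a subbundle of $N_X|_D$, with quotient $\Oo_D(f)(\Gamma)$. Let $N'$ be the kernel of $N_X\to\Oo_D(f)(\Gamma)$. In our coordinates $N'$ consists of the maps $\phi\colon\Ii_X\to\Oo_X$ with $\phi(xz)\in z\Oo_X$. Hence restriction to $C$ gives
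$$0\to\Ll|_D(-\Gamma)\to N'\to N_C\to0.$$
The first assumption and $h^2(\Oo_S(-1))=0$ give $h^1(\Ll(-1)|_D(-\Gamma))=0$. By duality on $D$, the second assumption and $h^1(\Oo_S(-3))=0$ give
$$h^1(\Oo_D(f-1)(\Gamma))=h^0(\Ll(-3)|_D(-\Gamma))=0.$$
Thus $h^1(N_X(-1))=0$. It follows that $h^1(N_X)=0$ and that $N_X$ is globally generated, so all the nodes can be smoothed (see \cite[Corollary 1.2]{Fl}).
\end{proof}

\subsection{Quadric sections}

If $h^1(N_C(-1))=0$, a general deformation of the smooth curve $C$ meets a given plane in a general set of points (\cite[Theorem 1.5]{Pe}). Its quadric sections need not be general, but the next lemma is a sufficient substitute. The splitting of monomials in the proof is similar to Dumnicki's method \cite{Du}.

\begin{lemma}\label{Lquad}
Let $C$ be a general deformation of a smooth connected curve of degree $\delta\ge2$ with $h^1(N(-1))=0$. Fix $\alpha,\beta\ge0$ and let $Q$ be a general quadric. If $n\le2\delta-\min\{\alpha,\beta\}$, then any $n$ points of $C\cap Q$ impose $\min\{n,(\alpha+1)(\beta+1)\}$ conditions on $|\Oo_Q(\alpha,\beta)|$.
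\end{lemma}

\begin{proof}
Set $\mu:=\min\{\alpha,\beta\}$, $T:=\{0,\dots,\alpha\}\times\{0,\dots,\beta\}$ and $\nu:=\min\{\sharp T,2\delta-\mu\}$. As $Q$ varies, the monodromy of $C\cap Q$ is the symmetric group (\cite{Har}). After ordering the rulings it still contains the alternating group. So all subsets of $C\cap Q$ of the same cardinality impose the same number of conditions. It is therefore enough to find one smooth transversal $Q$ for which $C\cap Q$ imposes at least $\nu$ conditions.

Let $c\le\alpha+\beta$ be maximal such that $T_1:=\{(i,j)\in T: i+j\le c\}$ has at most $\delta$ elements. If $T_1\ne T$, then $\sharp T_1\ge\delta-\mu$. So there is $T_2\subseteq T\setminus T_1$ with $\sharp T_2\le\delta$ and $\sharp T_1+\sharp T_2\ge\nu$.

Consider $Q_t=\{x_0x_3=tx_1x_2\}$, with affine coordinates $x=x_1/x_0$ and $y=x_2/x_0$. For $t\ne0$ the monomials $x^iy^j$, $(i,j)\in T$, form a basis of $H^0(\Oo_{Q_t}(\alpha,\beta))$. Over $\KK[[t]]$ the points of $C\cap Q_t$ form two groups of $\delta$ points, which specialize to $C\cap\{x_3=0\}$ and $C\cap\{x_0=0\}$. On the first group $x,y$ are units. On the second group $tx=x_3/x_2$ and $ty=x_3/x_1$ are units.

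Evaluate the monomials of $T_1\cup T_2$ at $\sharp T_1$ points of the first group and $\sharp T_2$ points of the second. Multiply the column of each $(i,j)\in T_2$ by $t^{i+j-c}$, and the rows of the second group by $t^c$. The new matrix has entries in $\KK[[t]]$ and is block triangular at $t=0$. Each diagonal block evaluates distinct monomials at general points of one of the two planes, so it is invertible. Hence a general $Q_t$ works.
\end{proof}

\section{Assertion $H(m)$}

Given $d,g$, set $\chi(t):=\binom{t+3}3-(td+1-g)$. We call $(m,d,g)$ \emph{admissible} if $m,d\ge1$, $g\ge0$, and both $p:=-\chi(m-1)=G_A(d,m)-g$ and $q:=\chi(m)$ are non-negative. Note that
\begin{equation}\label{eqpq}
p+q=\binom{m+2}2-d.
\end{equation}

\medskip
\noindent\textbf{Assertion} $H(m)$: For every admissible $(m,d,g)$ there is a smooth connected curve $X$ of degree $d$ and genus $g$ such that
\begin{equation}\label{eqH}
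h^0(\Ii_X(m-1))=h^1(\Ii_X(m))=h^2(\Ii_X(m-1))=h^1(N_X(-1))=0.
\end{equation}

For such an $X$ the sheaf $\Ii_X$ is $(m+1)$-regular, so $X$ has maximal rank.

We attach either a plane curve of degree $k$, with $1\le k\le m+1$, or a curve of type $(3,b)$ on a quadric, with $m\ge8$ and $3\le b\le m-1$. In each case define integers by the following table, where $e:=\min\{p,h\}$.
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c}
 &\text{plane}&\text{quadric}\\ \hline
h&m+1-k&2m-2-b\\
n&\binom h2+e&(m-3)(m-b)+e\\
d'&d-k&d-3-b\\
j&d'-n&2d'-n\\
g'&g+1-j-\binom{k-1}2&g+3-2b-j\\
j_{\min}&\max\{1,\binom{k-1}2\}&\max\{m-b,b-2\}\\
j_{\max}&\binom{k+1}2&3b
\end{array}$$

\begin{lemma}\label{Lstep}
Let $(m,d,g)$ be admissible with $m\ge3$, and assume $H(m-1)$ and $H(m-2)$. Suppose that for some $k$ or $b$ we have
$$j_{\min}\le j\le j_{\max},\qquad h\le p+q,\qquad g'\ge0.$$
Then some smooth connected curve of degree $d$ and genus $g$ satisfies \eqref{eqH}.
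\end{lemma}

\begin{proof}
Let $S$ be a general plane or quadric, of degree $f$, and let $\Ll=\Oo_S(k)$ or $\Oo_S(3,b)$. The bundles $\Ll^{-1}(m-1)$ and $\Ll^{-1}(m)$ have no higher cohomology, and their spaces of sections have dimensions $n-e$ and $n+h-e$. A direct computation shows that the invariants of $(m-f,d',g')$ are
\begin{equation}\label{eqpq'}
p'=p-e\ge0,\qquad q'=q-h+e\ge0.
\end{equation}
So this triple is admissible. Let $C$ be a general deformation of a curve given for it by $H(m-f)$. Write $C\cap S=\Gamma\sqcup\Sigma$ with $\sharp\Gamma=j$ and $\sharp\Sigma=n$.

The set $\Gamma$ imposes the expected number of conditions on $\Ll(-1)$ and $\Ll(-3)$, and so does $\Sigma$ on $\Ll^{-1}(m-1)$ and $\Ll^{-1}(m)$. For the plane this holds because $C\cap S$ is general. For the quadric it follows from Lemma \ref{Lquad}, because $n\ge2$ and $j\ge m-b$.

Since $h^0(\Ll(-3))\le j\le h^0(\Ll(-1))$, Lemma \ref{Lglue} gives a smoothable connected curve $X$ of degree $d$ and arithmetic genus $g$, with $h^1(N_X(-1))=0$. The other three vanishings follow from \eqref{eqres}. By semicontinuity all four hold for a general smoothing of $X$.
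\end{proof}

\begin{lemma}\label{LH}
$H(m)$ holds for all $m\ge1$. In particular, for $d\ge1$ and $0\le g\le G_A(d)$ there is a smooth connected curve $X$ of maximal rank, degree $d$ and genus $g$, with $h^1(N_X(-1))=0$.
\end{lemma}

\begin{proof}
The second statement follows from the first by taking the largest $m$ with $g\le G_A(d,m)$.

Let $(m,d,g)$ be admissible. If $d\ge g+3$, a general non-special curve has maximal rank (\cite{Hi1,BE1}) and $h^1(N(-1))=0$ (\cite[\S3]{La1}). It satisfies \eqref{eqH}; note that $m=1$ forces $g=0$. Lines and conics also satisfy \eqref{eqH}. So we may assume $g\ge\max\{1,d-2\}$. Then $p\ge0$ gives $m\ge3$ and $(m-2)d>\binom{m+2}3-4$, that is,
\begin{equation}\label{eqlow}
6d\ge m^2+5m+13.
\end{equation}
By induction on $m$ it suffices to check the inequalities of Lemma \ref{Lstep}.

\quad(a) Assume $d>(m+1)^2/4$. We use a plane. Set $k_0:=\lfloor m/2\rfloor+1\ge2$, and let $k\ge k_0$ be minimal with $j\le\binom{k+1}2$. By \eqref{eqpq} we have $k\le m+1$.

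If $k=k_0$, then $d>\lfloor(m+1)^2/4\rfloor=\binom k2+\binom{h+1}2$, which gives $j\ge\binom{k-1}2$. This implies $j\ge1$ if $m\ge4$. If $m=3$, then $d\ge7$ and $j\ge2$. If $k>k_0$, the minimality of $k$ gives
\begin{equation}\label{eqd'}
d'\ge\binom k2+\binom{h+1}2+e,
\end{equation}
so $j\ge\binom k2$. Thus $j\ge j_{\min}$ in all cases.

From \eqref{eqpq} and $j\le\binom{k+1}2$ we get $p+q\ge k(h-1)+h-e$. This is at least $h$ if $h\ge2$. If $h=1$, it gives $p+q\ge1$ because $e\le p$. So $h\le p+q$, and \eqref{eqpq'} holds.

Since $g\ge d-2$, we have $g'\ge\binom h2+1-\binom{k-2}2$. This is non-negative if $k=k_0$ or $k\le4$. In the remaining cases we use $q'\ge0$, which reads
$$g'\ge(m-1)\Bigl(d'-\frac{m^2+4m+6}6\Bigr).$$
If $m\ge5$, then \eqref{eqd'} gives $d'\ge m(m+2)/4\ge(m^2+4m+6)/6$. Otherwise $(m,k)=(4,5)$ and $d'\ge10$. Hence $g'\ge0$.

\quad(b) Assume $d\le(m+1)^2/4$. Then $m\ge8$ by \eqref{eqlow}. We use a quadric, and we write $j(b)$ and $j_{\min}(b)$ to show the dependence on $b$. By \eqref{eqpq} we have $p+q\ge(m+1)(m+3)/4\ge2m\ge h$.

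Set $b_0:=\lfloor m/2\rfloor\ge4$ and $b_1:=\lceil2m/3\rceil+1\le m-1$. From $e\le h$, $m-b_1\le(m-3)/3$ and \eqref{eqlow} we get
$$j(b_1)-j_{\min}(b_1)\ge2d-2-4m-(m-5)(m-b_1)\ge(m-8)/3\ge0.$$
Let $b\ge b_0$ be minimal with $j(b)\ge j_{\min}(b)$. Then $b\le b_1\le(2m+5)/3$. We claim that
\begin{equation}\label{eqj}
j(b)\le\max\{2m-b-4,\ m+b-8\}.
\end{equation}
If $b>b_0$, this follows from $j(b)\le j(b-1)+m-4$ and the minimality of $b$. If $b=b_0$, the bound on $d$ gives $j(b)\le3b-6$ for even $m$ and $j(b)\le2b-2$ for odd $m$. Both imply \eqref{eqj}.

Now \eqref{eqj} gives $j\le3b$ and $2b+j\le3m-3$. By \eqref{eqlow} we have $d\ge3m-4$. Hence $g'\ge d+1-(2b+j)\ge0$.
\end{proof}

\section{With a constant degree $d$}

Fix $d$, and let $A(d)$ be the set of genera of connected characters of degree $d$. By (GP1) and (GP2) these are the genera of smooth ACM curves of degree $d$. If $\binom{s+1}2\le d$, there is a unique character of length $s$ and degree $d$ whose entries differ by at most $1$. Call it \emph{balanced} and let $g_s$ be its genus. It minimizes $v$ among characters of length $s$ and degree $d$, and
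\begin{equation}\label{eqgs}
g_s\le L(s)+s/8.
\end{equation}
For the largest $s$ with $\binom{s+1}2\le d$ the entries are $s$ or $s+1$, and $g_s=G_A(d,s)\le G_A(d)$.

\begin{remark}\label{Rfire}
Suppose that $n$ occurs at least three times in a connected family of $s$ integers. Replace two copies of $n$ by $n-1$ and $n+1$. The family stays connected, its sum is unchanged, and $v$ increases by $1$. Since $v\le w(s)$, after finitely many such moves no value occurs more than twice. The family then splits into two sets of distinct integers, of sizes $\lceil s/2\rceil$ and $\lfloor s/2\rfloor$. At that point
$$v\ge w(\lceil s/2\rceil)+w(\lfloor s/2\rfloor)\ge2w(s/2)=(s^3-4s)/96.$$
\end{remark}

\begin{lemma}\label{Llong}
If $s\ge16$ and $\binom{s+1}2\le d<s^2$, then $A(d)$ contains all integers in $[g_s,g_{s-1}]$.
\end{lemma}

\begin{proof}
Apply the moves of Remark \ref{Rfire} to the balanced character of length $s$. Each move raises the genus by $1$. If an entry $s-1$ appears, stop and delete it. By \eqref{eqchar} the deletion changes neither $d$ nor $g$. It leaves a connected character of length $s-1$, so we have reached a genus $\ge g_{s-1}$.

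Otherwise we reach a genus $\ge L(s)+(s^3-4s)/96$. This suffices, because \eqref{eqL} and \eqref{eqgs} give
$$g_{s-1}-L(s)\le\frac{s(s+1)^2}{8(s-1)}+\frac s8\le\frac{s(s+5)}8\le\frac{s^3-4s}{96}.\qedhere$$
\end{proof}

\begin{lemma}\label{Lshort}
If $18\le s\le\sqrt d$, then $A(d)$ contains all integers in $[g_s,L(s)+w(s-8)]$.
\end{lemma}

\begin{proof}
Set $N:=d+\binom s2$. Every connected family of $s$ integers with sum $N$ is a character of degree $d$, because its least entry is at least $\bar n-(s-1)/2=d/s\ge s$. By Remark \ref{Rfire}, $A(d)$ contains all integers from $g_s$ to $L(s)+2w(s/2)$.

Fix $\ell$ with $\lceil s/2\rceil\le\ell\le s-9$ and set $r:=s-\ell$, so that $9\le r\le\ell$. Choose a block of $\ell$ consecutive integers whose mean $c$ satisfies $|N-sc|\le s/2$. Add $r$ integers, differing from each other by at most $1$, so that the total sum is $N$. Their mean is $c+\theta$, with $|\theta|\le s/(2r)\le1/2+\ell/18$. For this family
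$$w(\ell)\le v\le w(\ell)+\frac{r\ell}{2s}\theta^2+\frac r8\le w(\ell)+\frac18\Bigl(\frac{\ell^2}r+r+\ell\Bigr)\le w(\ell)+\frac{\ell^2}{24}.$$

Among the $r$ added integers there are four disjoint pairs of equal ones. Replace each of these pairs $(a_i,a_i)$ by $(a_i-y_i,a_i+y_i)$, with integers $0\le y_i\le4\ell/9$. Every added integer is now at distance $<(\ell+3)/2$ from $c$. It therefore lies in the block or next to it, and the family is connected. The replacement increases $v$ by $\sum y_i^2$. By Lagrange's theorem this can be any integer in $[0,16\ell^2/81]$.

For $\ell\ge9$ we have
$$\frac{16\ell^2}{81}\ge\frac{(\ell+1)(4\ell+1)}{24}=w(\ell+1)-w(\ell)+\frac{(\ell+1)^2}{24}.$$
So $A(d)$ contains every integer $g$ with
$$w(\ell)+\frac{\ell^2}{24}\le g-L(s)\le w(\ell+1)+\frac{(\ell+1)^2}{24}.$$
As $\ell$ varies these intervals are adjacent. The last one ends above $w(s-8)$. The first one starts below $w((s+3)/2)$, which is at most $2w(s/2)$ for $s\ge18$.
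\end{proof}

\begin{lemma}\label{Lchain}
Let $t$ be an integer with $21\le t\le\sqrt d$ and
\begin{equation}\label{eqstar}
L(t)-L(t+1)+t/8\le w(t-7).
\end{equation}
Then $A(d)$ contains all integers in $[G_A(d),U(t)-t(t-7)]$.
\end{lemma}

\begin{proof}
By \eqref{eqL}, inequality \eqref{eqstar} remains true when $t$ is replaced by $s-1$, for any $s$ with $t<s\le\sqrt d$. With \eqref{eqgs} this gives $g_{s-1}\le L(s)+w(s-8)$. By Lemmas \ref{Llong} and \ref{Lshort}, $A(d)$ therefore contains the integers of $[g_s,g_{s-1}]$ for every $s>t$ with $\binom{s+1}2\le d$. Finally apply Lemma \ref{Lshort} with $s=t$, and note that $w(t)-w(t-8)=t^2-8t+21\le t(t-7)$.
\end{proof}

\begin{remark}\label{R26}
Let $d=26$. The connected characters of length $6$ have genera $75,76,77$. Those of length $5$ have genera $77,78,80$, and shorter ones have genus at least $L(4)=83$. So $79\notin A(26)$, and $79>G_A(26)=75$.

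On the other hand, let $E$ be a null correlation bundle. A general section of $E(5)$ vanishes on a smooth connected curve $X$ of degree $26$ and genus $79$. We have $s(X)=6$, and $h^1(\Ii_X(t))\ne0$ only for $t=4$. So $X$ has maximal rank, and Theorem \ref{T2} fails for $d=26$.
\end{remark}

\section{Types and reflexive sheaves}

\begin{lemma}\label{Ltype}
A smooth connected curve $X$ of maximal rank satisfies \eqref{eqdg} and \eqref{eqhf}.
\end{lemma}

\begin{proof}
For $t\ge s$ restriction to a general plane gives
$$0\to H^1(\Ii_\Gamma(t))\to H^2(\Ii_X(t-1))\to H^2(\Ii_X(t))\to0.$$
By (GP1) we get $h^2(\Ii_X(s+n))=\sum b_i\binom{i-n-1}2$ for $n\ge-1$. Computing $\chi(s-1)$ and $\chi(s)$ now gives \eqref{eqdg}.

We have $\binom{i-n-1}2+\binom{n-i+2}2=(n-i+2)(n-i+1)/2$ for all $n$. Hence
$$h^0(\Ii_X(s+n))-h^1(\Ii_X(s+n))-\sum b_i\tbinom{n-i+2}2-\tbinom{n+2}3-(M+1)\tbinom{n+1}2$$
is a polynomial of degree $\le1$ in $n$ for $n\ge-1$. Its values at $-1$ and $0$ are $-p$ and $q$. This proves \eqref{eqhf}.
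\end{proof}

By an \emph{$(M,p,q)$-sheaf} we mean a $1$-regular reflexive sheaf $F$ on $\PP^3$ with
$$c_1(F(1))=M,\qquad h^0(F(-1))=0,\qquad h^1(F(-1))=p,\qquad h^0(F)=q.$$
If $F$ has rank $r$, Riemann--Roch gives, for $n\ge0$,
\begin{equation}\label{eqF}
h^0(F(n))=r\tbinom{n+2}3+M\tbinom{n+1}2+(p+q)n+q.
\end{equation}
In rank two, the conditions $\chi(F(-1))=-p$ and $\chi(F)=q$ are equivalent to the following values of the Chern classes of $F(1)$:
\begin{equation}\label{eqchern}
c_2=\tbinom{M+1}2-p-q,\qquad c_3=\tbinom{M+2}3-(M+2)p-Mq=Mc_2-2\tbinom{M+1}3-2p.
\end{equation}
Recall from \cite{Ha} that a sheaf of homological dimension $\le1$ which is locally free outside a finite set is reflexive. Recall also that a rank two reflexive sheaf has $c_3\ge0$, with equality only if it is locally free.

\begin{lemma}\label{Lnec}
Let $X$ be a smooth connected curve of maximal rank which is not ACM and has $k\ge2$. Then its type satisfies condition {\rm(ii)} of Theorem \ref{T3}.
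\end{lemma}

\begin{proof}
For each $a\ge3$ choose a basis of
$$\mathrm{Ext}^1(\Ii_X(s),\Oo(-a))=H^2(\Ii_X(s+a-4))^\vee=H^0(\omega_X(4-s-a)).$$
These finitely many classes define an extension $0\to P\to E\to\Ii_X(s)\to0$, where $P$ is a sum of line bundles $\Oo(-a)$ with $a\ge3$. Since $k\ge2$, there is at least one class. As $X$ is integral, $\mathcal{E}xt^1(E,\Oo)$ then has finite support, so $E$ is reflexive. By construction $h^2(E(n))=0$ for $n\ge-1$, and $H^1(E(n))=H^1(\Ii_X(s+n))$ for all $n$.

Write $E=E_0\oplus P'$, where $P'$ is a sum of line bundles $\Oo(-a)$ with $a\ge2$ and $E_0$ has no such summand. We claim that $h^3(E_0(-2))=0$. If not, take the largest $a\ge2$ with $h^3(E_0(a-4))\ne0$. Duality gives a non-zero map $E_0(a)\to\Oo$. But $E_0$ is $a$-regular, so $E_0(a)$ is globally generated and this map splits, a contradiction.

Thus $E_0$ is an $(M_1,p,q)$-sheaf for some $M_1$. Its rank $r$ is at least $2$, because $X$ is not ACM. Since $E_0(1)$ is globally generated and $h^0(E_0)>0$, restriction to a general line gives $M_1\ge1$. Comparing \eqref{eqF} and \eqref{eqhf} for $n=1,2$ gives
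$$M_1=M+2-r\le M,\qquad b_2=r-1+h^0(P'(2))>0.$$
By (GP1) all of $b_2,\dots,b_k$ are positive.

A general map $\Oo(-1)^{r-2}\to E_0$ degenerates only on a finite set, and its cokernel $F$ is an $(M_1,p,q)$-sheaf of rank two. By \eqref{eqchern} and $c_3\ge0$, inequality \eqref{eqc3} holds for $M_1$. It can be written as $p/M+q/(M+2)\le(M+1)/6$, so it also holds for $M\ge M_1$.

Finally suppose that $(M,p,q)=(5,0,7)$ or $(7,0,12)$. Then $M_1=M$ and $c_3=0$, so $F$ is a bundle. Its normalized twist $F_0$ is stable with $c_1=-1$. In the first case $c_2(F_0)=2$ and $h^0(F_0(1))=0$. In the second case $c_2(F_0)=4$ and $h^0(F_0(2))=0$. No such bundles exist, by \cite{HS} and \cite{BM} respectively.
\end{proof}

A rank two reflexive sheaf $F$ is \emph{curvilinear} if at each singular point it is the cokernel of $(x,y,z^n)\colon\Oo\to\Oo^3$, for some local coordinates and some $n\ge1$. It has \emph{seminatural cohomology} if for each $t\ge-2-c_1/2$ at most one group $H^i(F(t))$ is non-zero. We use the following theorem of Hirschowitz (\cite{Hi2}, see also \cite{HH}).

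\begin{itemize}
\item[(Hi)] \emph{Let $c_1,c_2,c_3$ be integers with $c_3\equiv c_1c_2\pmod 2$, and set $\Delta:=4c_2-c_1^2$. If $0\le c_3\le\Delta-4$ and $(\Delta,c_3)\ne(7,0),(15,0)$, then there is a curvilinear rank two reflexive sheaf on $\PP^3$ with these Chern classes and seminatural cohomology.}
\end{itemize}

\begin{lemma}\label{Lmin}
Fix $p\ge0$ and $q\ge1$. Let $M$ be the least positive integer such that \eqref{eqc3} holds and $(M,p,q)\ne(5,0,7),(7,0,12)$. Then there is a curvilinear $(M,p,q)$-sheaf of rank two.
\end{lemma}

\begin{proof}
If $M\le3$, the triple is $(1,0,1)$, $(2,0,2)$, $(3,0,3)$ or $(3,1,1)$. Take respectively $\Oo\oplus\Oo(-1)$, $\Oo^2$, and the cokernels of general maps $\Oo(-1)\to\Oo^3$ and $\Oo(-1)^2\to\Oo\oplus\Omega^1(1)$. By generic smoothness these maps drop rank by one on a reduced finite set, so their cokernels are curvilinear.

Let $M\ge4$. Set $c_1:=M$ and define $c_2,c_3$ by \eqref{eqchern}. Then $c_3\ge0$, $c_3\equiv c_1c_2\pmod2$, and
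$$\Delta=\frac{M^2-4}3+\frac{4(2p+c_3)}M=c_2-1+\frac{3(2p+c_3)}M.$$
By the first expression, $(\Delta,c_3)=(7,0)$ or $(15,0)$ occurs only for the triples $(5,0,7)$, $(7,0,12)$ and $(5,5,0)$, all of which are excluded.

We check that $\Delta-c_3\ge4$. For $(6,0,7)$ and $(8,0,12)$ its values are $6$ and $8$. In the other cases \eqref{eqc3} fails for $M-1$, which means that $c_3<c_2$. If $c_3>M$, the second expression gives $\Delta-c_3>3$. If $c_3\le M$, the first gives $\Delta-c_3\ge(M^2-4)/3-(M-4)\ge4$.

Let $F(1)$ be given by (Hi). Since $\chi(F)=q>0$ and $\chi(F(-1))=-p\le0$, we have $h^1(F)=h^0(F(-1))=h^2(F(-1))=0$. By duality $h^3(F(-2))=h^0(F(-M))=0$. So $F$ is an $(M,p,q)$-sheaf.
\end{proof}

\begin{remark}\label{Rsmooth}
If $G$ is curvilinear and globally generated, the zero scheme of a general section is a smooth curve, possibly empty (\cite{HH}). Where $G$ is locally free this is generic smoothness. At a singular point the section lifts to $(a,b,c)\in\Oo^3$ with $c$ a unit, and the ideal of the zero scheme is $(cx-az^n,cy-bz^n)$.
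\end{remark}

\begin{lemma}\label{Lsuf}
Every sequence satisfying condition {\rm(ii)} of Theorem \ref{T3} is the type of a smooth connected curve of maximal rank.
\end{lemma}

\begin{proof}
Let $G$ be curvilinear with $G(i)$ globally generated. Take a general section $\tau$ of $G(i+1)$ and a general linear form $l$, and set
$$G':=\mathrm{coker}\bigl((\tau,l)\colon\Oo(-i-1)\to G\oplus\Oo(-i)\bigr).$$
Off the plane $l=0$ we have $G'\cong G$. Along this plane $G$ is locally free, and $(\tau,l)$ vanishes on a reduced finite set by Remark \ref{Rsmooth}. So $G'$ is curvilinear, $G'(i)$ is globally generated, and $c_1(G')=c_1(G)+1$. Moreover
$$h^1(G'(n))=h^1(G(n)),\qquad h^0(G'(n))=h^0(G(n))+\tbinom{n-i+2}2.$$

By Lemma \ref{Lmin} there is a curvilinear $(M_1,p,q)$-sheaf $F$ with $M_1\le M$. Set $b_1:=M-M_1+1$. Starting from $F$, apply the operation above $b_i-1$ times for $i=1,\dots,k$, in this order. We get a curvilinear sheaf $G$ with $c_1(G)=s-k-1$ and $G(k)$ globally generated. General sections of $G(k+1)$ and $G(k)$ give
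$$0\to\Oo(-k-1)\to G\to\Ii_X(s)\to0,\qquad0\to\Oo(-k)\to G\to\Ii_Y(s-1)\to0,$$
with $X$ and $Y$ smooth. We have $h^0(\Ii_X(s-1))=0$, so $X\ne\emptyset$. The curve $X$ is connected, because $h^1(\Ii_X)=h^1(G(-s))=h^1(\Ii_Y(-1))=0$.

We have $h^0(\Ii_X(s))=q$ and $h^1(\Ii_X(s+n))=h^1(F(n))$. So $X$ has maximal rank and the required invariants $s,p,q$. By \eqref{eqF} and the identity $\binom{n+2}3-\binom{n-k+2}3=\sum_{i=1}^k\binom{n-i+2}2$, its Hilbert function is given by \eqref{eqhf} with the prescribed $M$ and $b_i$. Given $p$ and $q$, that formula determines $M,b_2,b_3,\dots$ in turn. So $X$ has the required type.
\end{proof}

\section{Proving Theorems \ref{T1}, \ref{T2} and \ref{T3}}

\begin{proof}[Proof of Theorem \ref{T1}]
The curves of Lemma \ref{LH} are smooth points of the Hilbert scheme, and so are ACM curves (\cite{El}). For the first statement it therefore suffices to show that $A(d)$ contains every integer $g$ with $G_A(d)<g\le Kd^{8/5}$.

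\quad(a) Assume $9\le d\le10^4$. For $d=9,\dots,13$ we have $\lfloor Kd^{8/5}\rfloor=10,12,14,16,18$ and $G_A(d)=9,11,14,17,20$. The pairs $(9,10)$ and $(10,12)$ come from the characters $(5,4,3)$ and $(5,4,4)$.

Let $d\ge14$, and let $y$ be the integer nearest to $\rho:=\sqrt{2d}$. Then
$$G_A(d)\ge G_A(d,y-1)=\frac{\rho^3}3-2d+1+\frac{y-(y-\rho)^2(y+2\rho)}6\ge\frac{\sqrt8}3d^{3/2}-2d.$$
The function $Kd^{1/10}+2d^{-1/2}$ is convex in $\log d$, and it is less than $0.94<\sqrt8/3$ at $d=14$ and at $d=10^4$. Hence $Kd^{8/5}\le G_A(d)$ for $14\le d\le10^4$.

\quad(b) Assume $d\ge10^4$. Set $x:=(12d^2)^{1/5}$, so that
$$Kd^{8/5}=\frac{d^2}{2x},\qquad\frac{d^2}{2x^2}=\frac{x^3}{24},\qquad65\le x\le\frac23\sqrt d.$$
Set $t:=\lceil x\rceil+8$. Then $t+1\le\sqrt d$. By \eqref{eqL} the left side of \eqref{eqstar} is at most $d^2/(2x^2)=x^3/24\le w(t-7)$. So Lemma \ref{Lchain} applies, and it suffices because
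$$U(t)-t(t-7)\ge\frac{d^2}{2x}-\frac{9x^3}{24}+\frac{d(x+4)}2-d\ge\frac{d^2}{2x}.$$

\quad(c) We estimate $\gamma(d)$ for large $d$. Set $\xi:=x-12d/(5x^2)$, so that $\xi=x+O(x^{1/2})$. Consider the two quantities
$$w(t-7)-t/8-\bigl(L(t)-L(t+1)\bigr)\qquad\text{and}\qquad U(t+1)-L(t).$$
By \eqref{eqL} and Taylor expansion at $x$, uniformly for $|t-\xi|\le x^{1/2}$, both are equal to
$$\frac{t^3}{24}-\frac{d^2}{2t^2}+\frac d2+O(x^2)=\frac5{24}x^2(t-\xi)+O(x^2).$$
So there is an integer $c$, independent of $d$, such that $t_1:=\lceil\xi\rceil+c$ satisfies \eqref{eqstar} and $t_2:=\lceil\xi\rceil-c$ satisfies $U(t_2+1)+1<L(t_2)$.

Lemmas \ref{LH} and \ref{Lchain} give $\gamma(d)>U(t_1)-t_1^2$. Suppose that a smooth connected curve of degree $d$ and maximal rank has genus $g=\lfloor U(t_2+1)\rfloor+1$. By Lemma \ref{Lacm} it is ACM with $s\le t_2$. Then \eqref{eqv} and \eqref{eqL} give $g\ge L(s)\ge L(t_2)$, a contradiction. Hence $\gamma(d)\le U(t_2+1)+1$.

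Near $\xi$ the derivative of $U$ is $O(d^{6/5})$. Therefore
$$\gamma(d)=U(\xi)+O(d^{6/5})=\frac{d^2}{2x}+\frac{dx}{10}+\frac{dx}2+O(d^{6/5}),$$
which is the stated formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The condition is sufficient by Lemma \ref{LH}. Set $r:=\lfloor\sqrt d\rfloor\ge40$. By Lemma \ref{Lacm}, necessity follows once we show that $A(d)$ contains all integers in $[G_A(d),U(r)]$.

We apply Lemma \ref{Lchain} with $t:=\lfloor5r/6\rfloor$. Set $s:=t+1\ge34$. We have $d<(r+1)^2\le(6s+4)^2/25$, hence $d-\binom s2\le1.02\,s^2$. By \eqref{eqL} the left side of \eqref{eqstar} is at most $0.55\,s^2$, while $w(s-8)\ge0.63\,s^2$. So \eqref{eqstar} holds. Finally
$$U(t)-U(r)=\frac{d(r-t)}2\Bigl(\frac d{rt}-1\Bigr)\ge\frac{r^2(r-t)^2}{2t}\ge\frac{r^3}{60}\ge\frac{5r}6\Bigl(\frac{5r}6-7\Bigr)\ge t(t-7).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
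In case (i) the triple $(s,d,g)$ is admissible with invariants $p,q$, and $H(s)$ gives a curve of the required type. Case (ii) is Lemma \ref{Lsuf}. In case (iii) apply (GP2) to the character with $b_i$ entries equal to $s+i$.

Conversely, let $X$ be smooth, connected and of maximal rank. If $k=1$, then (i) holds. If $k\ge2$ and $X$ is not ACM, then (ii) holds by Lemma \ref{Lnec}. Let $k\ge2$ and let $X$ be ACM, so that $p=0$. Let $a_0$ and $a_1$ be the numbers of entries $s$ and $s+1$ in its character. Then $M=a_0+a_1$, and $q=a_0+1$ by \eqref{eqdg} and \eqref{eqchar}. If $M=0$, connectedness gives (iii). If $M>0$, it shows that $a_1,b_2,\dots,b_k$ are positive. Then $q\le M$, and (ii) holds because $M^2\le\binom{M+2}3$.
\end{proof}

\end{document}
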